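\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\cW{\mathcal W}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{prb}[theo]{Problem}
\newtheorem{ques}[theo]{Question}
\newtheorem{Claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title{Non-uniformly hyperbolic attractors of the plane\\ with dimension close to two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $D<2$ and every finite $R\ge3$, we construct an open set of $C^R$ diffeomorphisms of the plane and a Hilbert cube of perturbations with the following property. Starting from any map of the open set, most perturbations have an ergodic hyperbolic SRB measure whose support has Hausdorff dimension greater than $D$ and contains a set of tangencies of dimension greater than $D-1$. This answers a problem of Berger and Yoccoz for families of finite smoothness with infinitely many parameters.
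\end{abstract}

\section*{Introduction}

In a strange attractor of the plane, the unstable curves are folded along the stable ones at a Cantor set of critical points. Benedicks and Carleson \cite{BC} selected a positive measure set of H\'enon maps for which all the critical values have expanding orbits. These maps have an SRB measure \cite{BY}. The selection was extended in \cite{MV,WY,Be}, always for a very small determinant, so that the SRB measure has dimension close to one. Palis and Yoccoz \cite{PY} treated horseshoes of dimension slightly above one. The recent results on the standard map \cite{OA,Sl} concern area preserving maps, which have no proper attractor.

Berger and Moreira \cite{BM} modelled the selection by the inclusion of one Cantor set in another. A regular Cantor set of dimension $d$, suitably rescaled, can be translated into a fat Cantor set of gap exponent $P$ when $d+P<1$. For the Pesin sets which they computed, $P$ approaches $1/2$ from above. So the critical values can be expected to fit in a Pesin set only if the attractor has dimension less than $3/2$. Berger \cite[Problem 0.8]{Be} asked for abundant attractors of dimension approaching $3/2$. Berger and Yoccoz asked for more.

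\begin{prb}[\cite{BeY}]\label{prb}
Given $D<2$, is there an open set of smooth families of diffeomorphisms of $\R^2$ which have, with positive probability, an ergodic hyperbolic SRB measure whose support has dimension at least $D$?
\end{prb}

The problem concerns attractors which are not uniformly hyperbolic. Let us call \emph{tangency} a point having a nonzero tangent vector which is contracted exponentially in both time directions. A uniformly hyperbolic set contains no tangency.

\begin{theo}\label{theoA}
Let $1<D<2$, $\eta>0$, and let $R\ge3$ be an integer. There exist a nonempty $C^R$-open set $\mathcal U$ of diffeomorphisms of $\R^2$, a rectangle $V$, and smooth functions $P_0,P_1,\dots$, with $P_0$ constant, such that the following holds for every $f\in\mathcal U$. The maps
\[f_\omega=f+\Big(\sum_i\omega_iP_i,\,0\Big),\qquad\omega\in[0,1]^\N,\]
form a continuous family of $C^R$ diffeomorphisms sending $V$ into its interior. For $\omega$ in a set of product measure greater than $1-\eta$, the map $f_\omega$ has an ergodic hyperbolic SRB measure $\mu$ such that:
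\begin{itemize}
\item[i)] the support of $\mu$ has Hausdorff dimension greater than $D$;
\item[ii)] the tangencies in this support form a set of Hausdorff dimension greater than $D-1$.
\end{itemize}
The basins of such measures fill a proportion at least $1-\eta$ of $V$.
\end{theo}

By Fubini's theorem, most choices of $(\omega_i)_{i\ge1}$ give a one-parameter family of translations in which most parameters have such an attractor.

\begin{rema}
The theorem falls short of Problem \ref{prb} in two respects. The smoothness is arbitrary but finite, and we do not obtain an open set of families with finitely many parameters. As in the problem, the large dimension is that of the support. The measure itself has dimension close to one.
\end{rema}

By ii), the critical set is far beyond the threshold of \cite{BM}, and we do not ask its orbits to expand at all times. Our maps are strongly dissipative except near a horseshoe of stable dimension close to one and of small unstable dimension. A critical orbit may lose its expansion at a given scale only if its \emph{past} stayed near this horseshoe for a much longer time. An orbit which comes close to this critical point has followed the same past, and has gained more expansion there than it will lose. The same feature of the past separates the critical point from its own returns. This provides a parameter which moves the critical value without moving these returns.

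The recovery after a fold is the binding argument of \cite{BC}, and our linearization radius is in the spirit of Tsujii \cite{Ts}. The final count, gaps times boxes, is that of \cite{BM}. Large families of independent perturbations are used as in Moreira--Yoccoz \cite{MY} and Kaloshin--Hunt \cite{KH}. The SRB measure comes from a theorem of Burguet \cite{Bu}.

Section \ref{sec1} introduces the family and the good parameters. Section \ref{sec2} states the selection theorem and a coding of orbits, and derives Theorem \ref{theoA}. The coding is established in section \ref{sec3} and the selection in section \ref{sec4}. Section \ref{sec5} discusses what remains open.

\section{Notations and definitions}\label{sec1}

\subsection{The family}

Fix $d\in(D-1,1)$. We choose integers
\[1\ll K\ll A\ll\Gamma\ll\gamma\ll M\ll1/\kappa\ll L,\]
each large in terms of $d$, $R$ and the previous ones. The letters $C,c$ denote positive constants depending only on $d$ and $R$, and $o(\cdot)$ refers to $L\to\infty$. Put
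\[Q=8L,\quad N=\lceil Q^\kappa\rceil,\quad\epsilon=Q^{-\gamma/2},\quad\beta=\epsilon^{1/(8A)},\]
\[I_k=[2\pi k-\tfrac12,2\pi k+\tfrac12]\quad(1\le k\le N),\qquad Z=\bigcup_{k=1}^N[2\pi k-1,2\pi k+1].\]
A point is said to lie in $Z$ if its abscissa does. Let $\lambda=Q^{-\vartheta}$, where $\vartheta:\R\to[\kappa/d,2\gamma]$ is smooth, equals $\kappa/d$ on the $I_k$ and $2\gamma$ off $Z$, and has derivatives bounded independently of $L$. Let $g(x)=\arctan(x/N)+x/L$. Let $\chi$ be smooth, with $0\le\chi'\le1$, $|\chi|\le20\epsilon$, and $\chi(y)=y$ for $|y|\le10\epsilon$. Define
\[F(x,y)=\big(L\sin x+\epsilon y,\ \lambda(x)\chi(y)-\epsilon g(x)\big),\qquad V=[-2L,2L]\times[-10\epsilon,10\epsilon].\]
For fixed $X$, the function $x\mapsto\lambda(x)\chi((X-L\sin x)/\epsilon)-\epsilon g(x)$ has derivative at most $-\epsilon g'/2$. Indeed $\cos x>0$ and $\lambda'=o(1/N)$ on $Z$, while $\lambda=\epsilon^4$ elsewhere. Hence $F$ is a diffeomorphism and $F^{-1}$ is $CL^2\epsilon^{-3}$-Lipschitz. Let $\mathcal U$ be the set of $C^R$ maps $f$ with $\|f-F\|_{C^3}<Q^{-3\gamma}$.

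Take a smooth $\varphi:\R^2\to[0,1]$ equal to $1$ for $|z|\le2$ and to $0$ for $|z|\ge3$. For each integer $\nu\ge\gamma/4$, the \emph{bumps of level $\nu$} are the functions
\[P(z)=\varphi(Q^{20\nu}(z-z_*)),\qquad z_*\in Q^{-20\nu}\Z^2,\ |z_*|\le3L.\]
After a rescaling of the coordinates of $\omega$, our family is
\[f_\omega=f+\Big(a+\sum_P\omega_PP,\,0\Big),\qquad a\in[0,2\pi],\quad\omega_P\in[0,Q^{-20(R+1)\nu}].\]
The series converges in $C^R$ and has norm at most $CQ^{-5\gamma}$. So $f_\omega$ is a diffeomorphism sending $V$ into its interior.

From now on we write $f=(f_1,f_2)$ for $f_\omega$. In all estimates we work on the strip $|y|\le1$ and replace $\chi(y)$ by $y$, which changes nothing on $V$. The Jacobian is then
\[J=L\lambda\cos x-\epsilon\lambda'y+\epsilon^2g'+O(Q^{1-3\gamma}).\]
Define the \emph{dissipation} $\sigma$ by $J=Q^{1-\sigma}$. The formulas give
\begin{equation}\label{b1}
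\begin{gathered}\|D^if\|\le Q/4\quad(1\le i\le3),\qquad\|\nabla\log J\|\le(\log L)^2,\\ \kappa/d\le\sigma\le\gamma+2,\qquad\sigma\ge\gamma+1\text{ off }Z,\end{gathered}
\end{equation}
\begin{equation}\label{b2}
\|Df_2\|,\ \|D^2f_2\|\le Q^{-\sigma(z)/3}\quad\text{on the ball }B(z,(\log L)^{-2}).
\end{equation}
From $\|(Df)^{-1}\|\le Q^\sigma/4$, the Lipschitz bound on the inverse and Taylor's formula, we get for $z,z'\in V$:
\begin{equation}\label{b3}
|f(z)-f(z')|\le Q^{-4\gamma}\ \Longrightarrow\ |z-z'|\le Q^{\sigma(z)}|f(z)-f(z')|.
\end{equation}

\subsection{Flat intervals}

Let $z_j=(x_j,y_j)$ be an orbit, with vectors $v_{j+1}=Df(z_j)v_j$. For $i\le j$ put
\[\sigma(i,j)=\sum_{i\le k<j}\sigma(z_k),\qquad J(i,j)=Q^{j-i-\sigma(i,j)},\qquad|v_j|/|v_i|=Q^{j-i-\Delta(i,j)}.\]
The \emph{deficit} $\Delta$ is additive and nonnegative.

\begin{defi}
The time interval $[i,j]$ is \emph{flat} if $\Delta(k,j)\le\sigma(k,j)/\Gamma$ for $i\le k<j$. It is \emph{weakly flat} if $\Delta(k,j)\le\sigma(k,j)/\Gamma+(j-k)/2$ for these $k$.
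\end{defi}

Consecutive flat intervals form a flat interval. By \eqref{b2}, the vector at the end of a weakly flat interval has slope $o(1)$.

We will compare the orbit with a second one $(z'_j,v'_j)$, whose parameter differs in at most one coordinate. The two maps then differ by $(\alpha P,0)$, where $P$ is a bump or $P=1$. Put
\[\xi_j=|z'_j-z_j|,\quad\zeta_j=\frac{|v_j\wedge(z'_j-z_j)|}{|v_j|},\quad\theta_j=\frac{|v_j\wedge v'_j|}{|v_j||v'_j|},\quad\alpha_j=|\alpha|\,\big(P+\epsilon^{-2}\|DP\|\big)(z'_j).\]
The orbits are \emph{$e$-aligned} at time $j$ if $\zeta_j\le\xi_j^2+e$ and $\theta_j\le\xi_j+e$. If moreover $e\le\xi_j/100$, and both $y'_j-y_j$ and the slope of $v_j$ are $o(1)$, then
\begin{equation}\label{hor}\xi_j\le2|x'_j-x_j|.\end{equation}
The \emph{radius} of $[0,p]$ is, with the normalization $|v_0|=1$,
\[\ell=(\log L)^{-3}\min_{0\le i<p}\frac{|v_p|}{Q^{p-i}|v_i|^2}.\]

\begin{lemm}\label{lin}
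Suppose $\xi_0\le\ell$, $\theta_0\le2\ell$ and $\zeta_0+\max_{0\le j<p}\alpha_j\le3\ell\xi_0$. Take $v'_0$ of norm one, making an acute angle with $v_0$. Then for $j\le p$,
\[z'_j-z_j=\pm\xi_0v_j+o(\xi_0|v_j|),\qquad v'_j=v_j+o(|v_j|).\]
\end{lemm}

\begin{proof}
As $|v_j|/Q^j$ decreases, $\ell Q^{j-i}|v_i|^2\le(\log L)^{-3}|v_j|$ for $i<j\le p$. By induction and Taylor's formula, the two errors are at most
\[2Q^j\zeta_0+\sum_{i<j}(Q/4)^{j-i}(4\xi_0^2|v_i|^2+\alpha_i),\qquad2Q^j\theta_0+\sum_{i<j}(Q/4)^{j-i}(2\xi_0|v_i|+\alpha_i)\,2|v_i|.\]
These are $o(\xi_0|v_j|)$ and $o(|v_j|)$.
\end{proof}

\begin{lemm}\label{align}
Let $[0,p]$ be flat. Suppose that for $0\le j<p$,
\[\xi_j\le(\log L)^{-2},\qquad\max\big(\xi_j/\xi_p,\ |v'_j|/|v'_p|\big)\le C^{p-j}|v_j|/|v_p|,\]
as is the case under Lemma \ref{lin}. If the orbits are $e$-aligned at time $0$, they are $e'$-aligned at time $p$, with $e'=Q^{-\sigma(0,p)/2}e+\max_{0\le j<p}\alpha_j$. When $e=\alpha=0$, weak flatness suffices.
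\end{lemm}

\begin{proof}
By \eqref{b2}, the second component of $v_{j+1}$ is at most $Q^{-\sigma(z_j)/3}|v_j|$, and so
\begin{align*}
v_{j+1}\wedge(z'_{j+1}-z_{j+1})&=J(z_j)\,v_j\wedge(z'_j-z_j)+O\big(Q^{-\sigma(z_j)/3}|v_j|(Q\xi_j^2+\alpha_j)\big),\\
v_{j+1}\wedge v'_{j+1}&=J(z_j)\,v_j\wedge v'_j+O\big(Q^{-\sigma(z_j)/3}|v_j||v'_j|(Q\xi_j+\alpha_j)\big).
\end{align*}
Iterate these identities, and put $B_l=\sum_{j<p}(CQ)^{p-j}Q^{-\sigma(j,p)/3}(|v_j|/|v_p|)^l$. We obtain
\[\zeta_p\le B_3\xi_p^2+B_1\max\alpha_j+Q^{-\sigma(0,p)/2}e,\qquad\theta_p\le B_3\xi_p+B_2\max\alpha_j+Q^{-\sigma(0,p)/2}e.\]
Flatness gives $B_l\le\sum_jQ^{-\sigma(j,p)/4}=o(1)$ for $l=1,2,3$. Weak flatness gives it for $l=3$.
\end{proof}

\subsection{Depth of a fold}

Let $z_0\in V$ and $v_0=(1,s)$ with $|s|\le1$. If $|\cos x_0|>1/2$, the \emph{depth} of $(z_0,v_0)$ is $r=0$. Otherwise $z_0\notin Z$, and we put
\[u_j=Df^{j-1}(z_1)(1,0),\qquad W_j=\langle v_j,u_j\rangle/|u_j|^2\qquad(j\ge1).\]
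An integer $n\ge1$ is \emph{admissible} if $J(0,j)\le\epsilon^{3/2}\beta^{3j}$ and $|u_j|\ge Q^{-2Aj}$ for $1\le j\le n$. The integer $1$ is admissible, and $W_1=L\cos x_0+O(\epsilon)$. The depth $r\in(0,\infty]$ is defined by
\[Q^{1-r}=\inf\{|W_n|+\beta^n:\ n\text{ admissible}\}.\]

\begin{lemm}\label{depth}
\begin{itemize}
\item[a)] If $j$ is admissible, $|v_j-W_ju_j|\le\epsilon^{1/2}\beta^{2j}$. If $j+1$ is admissible, $|W_{j+1}-W_j|\le\epsilon^{1/2}\beta^{2j}$. For all $j\ge1$,
\begin{equation}\label{drop}|v_j|\le4Q^{j-r}+\beta^j.\end{equation}
\item[b)] If $n$ is admissible for two orbits, then
\[W'_n-W_n=L(\cos x'_0-\cos x_0)+o(\xi_0+\theta_0)+O\Big(\sum_{j\ge0}\beta^j\alpha_j\Big).\]
\item[c)] If both orbits have depth at least $r>0$ and $|x'_0-x_0|\le1$, then
\[|x'_0-x_0|\le CQ^{-r}+o(\xi_0+\theta_0)+\sum_{j\ge0}\beta^j\alpha_j.\]
\end{itemize}
\end{lemm}

\begin{proof}
The second component $v_1^y=-\epsilon g'(x_0)+O(\epsilon^4)$ is of the order of $J(z_0)/\epsilon$. Thus $u_j\wedge v_j=v_1^yJ(1,j)=O(\epsilon^{1/2}\beta^{3j})$. Moreover
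\begin{equation}\label{incr}
W_{j+1}-W_j=(u_j\wedge v_j)\,\frac{\langle Df(z_j)u_j^\perp,u_{j+1}\rangle}{|u_j|^2|u_{j+1}|^2}.
\end{equation}
Since $\beta\ll Q^{-CA}$, the first two bounds follow. Take $n$ admissible with $|W_n|+\beta^n\le2Q^{1-r}$. For $j\le n$ these bounds give $|v_j|\le2Q^{j-r}+\beta^j$. For $j>n$ we use $|v_j|\le Q^{j-n}|v_n|$. This proves \eqref{drop}, the case $r=\infty$ being a limit.

The two orbits and their vectors differ at time $j+1$ by at most $Q^{Cj}E_j$, where $E_j=\xi_0+\theta_0+\max_{i\le j}\alpha_i$. By \eqref{b1} the same holds for $\log|u_j\wedge v_j|$. So the two values of \eqref{incr} differ by $o(\beta^{2j}E_j)$, and summing gives b).

For c), choose $n$ as above for each orbit and keep the smaller one. By a), $W_n$ and $W'_n$ are $O(Q^{1-r})$. We conclude by b), since $|\sin|\ge1/2$ between $x_0$ and $x'_0$.
\end{proof}

\subsection{Good parameters}

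A \emph{germ} is an orbit $(z_j,v_j)_{j\ge-m}$ in $V$ such that $[-m,0]$ is flat. If $m=0$ we ask $v_0$ to be horizontal. Its \emph{memory} is $\sigma(-m,0)$, and its depth is that of $(z_0,v_0)$.

An integer $\nu\ge\gamma/4$ is \emph{heavy} for the germ if $M\nu\le m$ and $\sigma(-M\nu,0)\le\nu$. An integer $n$ is \emph{light} if $n\le\gamma/3$, or if $[n/K,Kn]$ contains no heavy integer. For a germ of positive depth we consider a weak and a strong condition.
\begin{itemize}
\item[$(\cW_n)$] For $1\le j\le n$, at least $j/A$ of the points $z_0,\dots,z_{j-1}$ are off $Z$, and $|u_j|\ge Q^{-Aj}$.
\item[$(\cS_n)$] If $n$ is light, at most $n/100$ of the points $z_0,\dots,z_{n-1}$ are in $Z$, and $|u_n|\ge Q^{0.99(n-1)}$.
\end{itemize}
Their \emph{orders} are respectively $A^2(n-1)$ and $(n-1)/1.8$. Under $(\cW_n)$ we have $J(0,j)\le\epsilon^{3/2}(Q\beta^4)^j$ for $j\le n$, so $n$ is admissible.

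\begin{defi}
A germ of depth $r$ is \emph{regular} if it satisfies all the conditions of order less than $r$. The parameter $\omega$ is \emph{good} if every condition, of index $n$ and order $\rho$, holds for every germ of depth greater than $\rho$, provided that $n\le\gamma/3$ or that the memory exceeds $2K\rho$.
\end{defi}

For a good parameter, a germ of depth $r$ is therefore regular if $r\le\gamma/6$ or if its memory is at least $2Kr$.

\section{Main result and its application}\label{sec2}

The following selection theorem is proved in section \ref{sec4}.

\begin{theo}\label{main}
The good parameters have probability $1-o(1)$, uniformly on $\mathcal U$.
\end{theo}

Its proof and its application both rely on a coding of orbits. We state it here and prove it in section \ref{sec3}.

\subsection{Coding of orbits}

\begin{lemm}\label{block}
A regular germ of finite depth $r$ has a flat interval $[0,p]$, called its \emph{block}, with $1\le p\le2r+1$ and with radius at least $Q^{-\Delta-o(1)}$, where $\Delta=\Delta(0,p)$. The block is of one of two kinds.
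\begin{itemize}
\item \emph{Light:} $r-o(1)\le\Delta\le1.02r+o(1)$, $\Delta\le0.6p$ and $r\le p$. If $r>0$, at least $p/2$ of the points $z_0,\dots,z_{p-1}$ are off $Z$.
\item \emph{Heavy:} $r\ge\gamma/6$, $\Delta\le2r$, $\sigma(0,p)\ge\Gamma r$, and some $\nu\in[r/K,2Kr]$ is heavy.
\end{itemize}
\end{lemm}

Let $z_1\in V$ be off $Z$, and carry the vector $u_1=(1,0)$ along its orbit. Put $k_1=1$. If $[1,k_i]$ is flat, the orbit defines a germ at time $k_i$, of depth $r_i$. If this germ is regular and $r_i<\infty$, let $[k_i,k_{i+1}]$ be its block. We denote its length by $p_i$, its deficit by $\Delta_i$, its radius by $\ell_i$, and its gain by $G_i=p_i-\Delta_i$.

A \emph{parsing} consists of $I\ge0$ successive blocks, ending at time $k=k_{I+1}$, and of a finite number $\Delta_{I+1}\in[0,r_{I+1}]$. Put $b_1=0$ and
\[h_i=\max(b_i,\Delta_i),\qquad b_{i+1}=h_i-G_i,\qquad q_i=\begin{cases}\min(b_i^-,\kappa)&\text{if }z_{k_i}\in Z,\\ \min(b_i^-,1)&\text{otherwise,}\end{cases}\]
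where $b^\pm=\max(\pm b,0)$. These numbers describe a curve which reaches time $k_i$ with length $Q^{-b_i}$ and is cut there into pieces of length $Q^{-h_i}$. The \emph{precision}, the \emph{cost} and the \emph{excess} of the parsing are
\begin{gather*}
t=\sum_{i\le I}G_i+h_{I+1},\qquad\Phi=\sum_{i\le I+1}\big(q_i+(\Delta_i-r_i)^+\big),\\
\cE=\Delta(1,k)+\Delta_{I+1}+\#\{1\le j\le k:z_j\in Z\}.
\end{gather*}

\begin{lemm}\label{count}
Let $U$ be the number of $j\in[1,k]$ with $z_j\notin Z$. Then:
\begin{itemize}
\item[a)] $|u_{k_i}|\ge Q^{(k_i-1)/3}$ and $(k_i-1)/3+\Delta_i\le t\le k+\max_j\Delta_j$, for all $i\le I+1$;
\item[b)] $\Phi\le C(U+k/A)$;
\item[c)] $\cE\le C(t-\Phi)+k/A$.
\end{itemize}
\end{lemm}

\begin{prop}\label{code}
Fix $k\le T$ and $\Phi_0$. The parsings, for all parameters, with final time $k$, precision at most $T$ and cost at most $\Phi_0$ can be divided into $Q^{\Phi_0+o(T)}$ classes with the following property.

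Take two parsings of one class, whose parameters differ in at most one coordinate. Suppose that at some time $k_{i_0}$ they are $e$-aligned and $\xi_{k_{i_0}}\le Q^{-b_{i_0}}$. Put $\xi_*=\xi_{k_{i_0}}/|u_{k_{i_0}}|$ and $\underline\xi_i=2^{-k_i}|u_{k_i}|\xi_*$. Suppose also that
\begin{equation}\label{source}
\begin{aligned}e+\max_{0<j<k_{i+1}}\alpha_j&\le\ell_i\,\underline\xi_i&&(i_0\le i\le I),\\ e+\sum_{j>0}\beta^{(j-k_i)^+}\alpha_j&\le\underline\xi_i/100&&(i_0\le i\le I+1).\end{aligned}
\end{equation}
Then $\xi_*\le2^kQ^{-t}$.
\end{prop}

\subsection{Proof of Theorem \ref{theoA}}

We use the following result.

\begin{theo}[Burguet {\cite[Main Theorem]{Bu}}]\label{Bur}
Let $f$ be a $C^2$ diffeomorphism of a compact surface, and put $\mathcal R(f)=\lim\frac1n\log^+\sup\|Df^n\|$. Almost every point whose upper exponent $\limsup\frac1n\log\|Df^n(z)\|$ exceeds $\mathcal R(f)/2$ lies in the basin of an ergodic SRB measure having this exponent.
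\end{theo}

Fix a good parameter.

\emph{The SRB measure.} Take a horizontal segment of length at most one in $V\setminus Z$, and parse the orbit of each of its points. At time $k_i$ use the terminal value $\min(r_i,k_i)$, and stop if $\cE>k_i/100$. If we do not stop, then $r_i\le k_i/100$ and the memory is at least $\gamma(0.99k_i-1)$. So the germ is regular and the parsing continues.

A point stopped at time $k$ has $t\le2k$ and $t-\Phi\ge ck$, by Lemma \ref{count}. Group these points according to $\lceil\Phi\log Q\rceil$, and apply Proposition \ref{code} with $i_0=1$ and $e=\alpha=0$. They form a set of length at most $Q^{-ck+o(k)}$, and the sum over $k$ is $o(1)$. Since $N=o(L)$, a proportion $1-o(1)$ of $V$ is never stopped. These points have upper exponent at least $0.99\log Q$.

Extend $f|V$ to a diffeomorphism of the sphere, so that every backward orbit outside $V$ tends to a source with multipliers $2$. Then $\mathcal R(f)\le\log Q$. By Theorem \ref{Bur}, almost every point which is never stopped lies in the basin of an ergodic SRB measure $\mu$ of exponent at least $0.99\log Q$. This measure has positive entropy, so it is hyperbolic.

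\emph{The support.} The conditional densities of $\mu$ are positive \cite{LY}, so its support contains the unstable manifold of almost every point. Let $(v_j)$ be the unstable vectors of a typical orbit. Moving the origin to a time $-j$ which maximizes $\Delta(-j,0)-j/50$, we may assume $\Delta(-j,0)\le j/50$ for all $j\ge1$.

Apply Lemma \ref{lin} on $[-p,0]$ to the segment of radius $\ell$ tangent to $v_{-p}$. Its image is a graph of slope $o(1)$, whose length is at least $(\log L)^{-3}Q^{0.96}$. Its $j$-th preimage is contracted by $2Q^{-0.98j}$. Letting $p\to\infty$, we find in the unstable manifold a Lipschitz graph over a whole period.

The image of this graph contains a graph over $[-L/3,L/3]$. In turn, a $1$-Lipschitz graph in $V$ over any $I_k$ is sent onto a $1$-Lipschitz graph containing one over $[-L/3,L/3]$. By compactness, for each $\mathbf k\in\{1,\dots,N\}^{\N}$ the support contains a graph $\mathcal G_{\mathbf k}$ over $[-L/3,L/3]$ whose $j$-th preimage lies over $I_{\mathbf k_j}$, for all $j\ge1$. These are unstable leaves of a uniformly hyperbolic horseshoe.

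On the $I_k$ we have $Q^\sigma\le CQ^{\kappa/d}$. By \eqref{b3}, all the graphs which meet a set of diameter $Q^{-4\gamma}(CQ^{\kappa/d})^{-n}$ have the same first $n$ symbols. Apply the mass distribution principle to the product of $dx$ and the uniform measure on the symbols. The union of the graphs has dimension at least $1+d-o(1)$, which proves i). Likewise, any set meeting all the graphs has dimension at least $d-o(1)$.

\emph{The tangencies.} It remains to find a tangency on each $\mathcal G_{\mathbf k}$. Along the past of its points, the tangent vector has deficit $o(1)$ at each step. So these points define germs of arbitrarily large memory, which are regular. By Lemma \ref{align}, the slope of $\mathcal G_{\mathbf k}$ is $C$-Lipschitz.

Write $w=Q^{1-r}$. At $x=\pi/2$ we have $w\le2\beta$. Consider a point with $0<w\le2\beta$, and put $m=\lceil r/A^2\rceil\ge2$. This point satisfies $(\cW_m)$. As $w\le Q^{-A^2m/3}$, the integer $m$ is admissible at all the points of the graph within distance $w$. By Lemma \ref{depth} a), $|W_m|\le3w$. By b), $W_m$ vanishes at one of these nearby points, where the new value of $w$ is at most $\beta^m\le w/2$. Repeating this, we converge to a point at which $|v_j|\le\beta^j$ for all $j\ge1$, by \eqref{drop}. This point is a tangency, and ii) follows.\qed

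\section{Proof of the coding}\label{sec3}

\begin{proof}[Proof of Lemma \ref{block}]
If $r=0$, take $p=1$. The deficit is $o(1)$, and all the assertions hold.

Let $r>0$, and put $w=Q^{1-r}$, $m=\lceil r/A^2\rceil$ and $n=\lceil1.8r\rceil$. By $(\cW_m)$, the integer $m$ is admissible, and $\beta^mQ^{n+Am}=o(w)$. The definition of the depth and Lemma \ref{depth} a) give
\begin{equation}\label{low}
w/2\le|W_m|\le3w,\qquad v_j=W_mu_j+O(\beta^mQ^{j-m})\quad(j\ge m).
\end{equation}
Put $H(j)=\sigma(0,j)/\Gamma-\Delta(0,j)$. The interval $[0,p]$ is flat exactly when $H(p)=\max_{[0,p]}H$.

Suppose that $n$ is light. By $(\cS_n)$ and \eqref{low}, $\Delta(0,n)\le r+(n-1)/100+o(1)\le1.02r+o(1)$. Let $p$ maximize $H$ on $[0,n]$. Then $\sigma(p,n)\le\Gamma\Delta(p,n)\le\Gamma n$. So $[p,n)$ contains at most $\Gamma n/\gamma$ times off $Z$, and at most $n/100$ times in $Z$. Hence $p\ge0.98n$. This gives the properties of a light block, the lower bound on $\Delta$ coming from \eqref{drop}.

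Suppose that $n$ is not light. Then $r\ge\gamma/6$ and there is a heavy $\nu$ as stated. By $(\cW_m)$ and \eqref{low}, $\Delta(0,m)\le r+(A+1)m\le2r$. Let $p$ maximize $H$ on $[0,m]$. Then $\sigma(0,p)\ge\Gamma H(m)\ge\gamma m/A-2\Gamma r\ge\Gamma r$, and the block is heavy.

In both cases $p-1\le1.8r$. So \eqref{drop} gives $|v_i|^2\le CQ^i$ for $i<p$, and the bound on the radius follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{count}]
We first show that the heavy blocks are negligible:
\begin{equation}\label{credit}
\sum_{j<i,\ j\text{ heavy}}r_j\le\frac{2K}M(k_i-1).
\end{equation}
Select the last heavy block $j<i$, with its heavy integer $\nu$. The window $[k_j-M\nu,k_j)$ lies in $[1,k_i)$. It has length at least $Mr_j/K$ and dissipation at most $2Kr_j$. So the heavy blocks which start in it have total depth at most $2Kr_j/\Gamma\le r_j$. Discard them, select the last heavy block starting before the window, and continue. The selected windows are disjoint, and \eqref{credit} follows.

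A light block has $G_j\ge0.4p_j$, and a heavy one has $G_j\ge p_j-2r_j$. With \eqref{credit}, this gives $\sum_{j<i}G_j\ge(k_i-1)/3$. The recursion defining $h_i$ gives $t=\max_i(\sum_{j<i}G_j+\Delta_i)$. This proves a).

We have $\sum q_i\le U+\kappa k$, and the light blocks have total depth at most $2U$. Together with \eqref{credit}, this proves b).

Since $G_i=\min(h_i,G_i)+b_{i+1}^-$, we have
\[t-\Phi=h_{I+1}+\sum_{i\le I}\Big[\min(h_i,G_i)-(\Delta_i-r_i)^++(b_{i+1}^--q_{i+1})\Big].\]
For a heavy block the bracket is at least $-3r_i$. For a light block, $G_i\ge\max(0.4,\frac23\Delta_i)$ and $(\Delta_i-r_i)^+\le\Delta_i/50+o(1)$. So the bracket is at least $0.9\min(h_i,G_i)-o(1)\ge0.6\Delta_i-o(1)$.

It is also at least $1/5$ when $z_{k_{i+1}}\in Z$. This is clear if $h_i\ge1/4$. If $h_i<1/4$, then $b_{i+1}<-1/2$, while $q_{i+1}\le\kappa$. Finally, each block has at most $2r_i$ interior times. Summing these bounds and using \eqref{credit}, we get c).
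\end{proof}

\begin{proof}[Proof of Proposition \ref{code}]
Replace $r_{I+1}$ by $\Delta_{I+1}$. We record the lengths $p_i$, the indices $i$ with $z_{k_i}\in Z$, and the integer parts of $r_i\log Q$, $\Delta_i\log Q$ and $b_i\log Q$. The $r_i$ and the $\Delta_i$ have sum at most $CT$, and their records determine each increment of $b_i\log Q$ up to $O(1)$. So there are at most $(\log Q)^{CT}=Q^{o(T)}$ such lists.

We then record digits of the abscissas $x_{k_i}$, using the following remark. If $|x-x'|\le B$, and $\lfloor x/B'\rfloor$ and $\lfloor x'/B'\rfloor$ agree modulo $\lceil B/B'\rceil+2$, then $|x-x'|\le B'$.

Suppose that at time $k_i$ the orbits are $(e+\max_{0<j<k_i}\alpha_j)$-aligned, and that their distance $\xi$ satisfies $\underline\xi_i\le\xi\le Q^{-b_i}$. This holds for $i=i_0$. By \eqref{source}, inequality \eqref{hor} applies. We proceed in three steps.
\begin{itemize}
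\item A first digit, with at most $CQ^{q_i}$ values, ensures $|x'-x|\le1$. We use either the remark or $\lfloor x\rfloor$ itself, which has at most $CN$ values in $Z$ and $CL$ values in all.
\item Lemma \ref{depth} c) and \eqref{source} now give $\xi\le CQ^{-r_i}$, at no cost.
\item A second digit, with $Q^{(\Delta_i-r_i)^++o(1)}$ values, ensures $\xi\le Q^{-h_i}/2$, and also $\xi\le\ell_i$ if $i\le I$.
\end{itemize}
If $i\le I$, then by \eqref{source} Lemmas \ref{lin} and \ref{align} apply to the block. They give the induction hypothesis at $k_{i+1}$.

The digits take $Q^{\Phi_0+o(k)}$ values in all. At the last step, $2^{-k}|u_k|\xi_*\le Q^{-h_{I+1}}$, which is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec4}

Proposition \ref{code} counts the futures of a critical point. The next Proposition, shown at the end of the section, counts its pasts.

\begin{prop}\label{past}
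Let $t\ge c\gamma$ and $\tau=t/K$. Let $P$ be $1$ or a bump of level at most $C\tau$, and freeze all the coordinates of $\omega$ except that of $P$. The germs of memory at least $t$ can be divided into $Q^{dt+C\tau}$ classes such that two germs of one class, with slopes $s,s'$ at time $0$, satisfy $|x'_0-x_0|\le1$ and
\begin{equation}\label{pastest}
\begin{gathered}|y'_0-y_0-s(x'_0-x_0)|\le|x'_0-x_0|^2+E,\\ |s'-s|\le|x'_0-x_0|+Q^{C\tau}E^{2/3},\end{gathered}
\end{equation}
where $E=|\alpha|+Q^{-t+C\tau}$. For the germs whose dissipation reaches $t$ within $CMt$ backward steps, $Q^{C\tau}$ classes suffice.
\end{prop}

\subsection{The first iterates}

Let $c_1=a\pm L$ and $c_{j+1}=a+L\sin c_j$. Outside a set of parameters $a$ of measure $o(1)$, we have for both signs
\begin{equation}\label{init}
|\cos c_j|,\ |\sin c_j|\ge1/\log L\qquad(1\le j\le\gamma).
\end{equation}
Indeed, where this holds before step $j$, we have $dc_j/da=(1+o(1))\prod_{i<j}L\cos c_i$. This derivative has distortion $1+o(1)$ on each interval that $c_j$ sends onto a period. Such intervals cover all but a proportion $o(1)$ of the remaining parameters. So step $j$ removes a proportion $o(1)$.

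We assume \eqref{init} from now on. For a germ of depth $r>0$, Lemma \ref{depth} a) gives $|\cos x_0|\le C(Q^{-r}+\epsilon^{1/2})$. Hence, for one of the signs,
\[|x_j-c_j|\le CQ^j(Q^{-2r}+\epsilon)\le Q^{-1/10}\qquad\big(1\le j\le\min(1.8r,\gamma/3)\big).\]
These points are off $Z$, and $u_j$ is expanded there by $Q^{1-o(1)}$. So all the required conditions with $n\le\gamma/3$ hold.

\subsection{A first failure}

Suppose that $\omega$ is not good. Choose a germ and a required condition which fails for it, with least possible order $\rho$. Its index satisfies $n>\gamma/3$. We speak of case $\cW$ or case $\cS$, and put respectively $\bar r=An/10$ or $\bar r=n/1000$. Thus $\bar r\le\rho$.

By minimality, the germ satisfies $(\cW_{n_0})$ with $n_0=\lceil\rho/A^2\rceil$. In particular
\begin{equation}\label{rich}\sigma(0,j)\ge\gamma\min(j,n_0)/A\qquad(j\ge1).\end{equation}
We parse the orbit of $z_1$. At each time $k_i$ which is reached,
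\begin{equation}\label{slow}\min(r_i,\bar r)\le A^3k_i.\end{equation}
Indeed, if $2k_i>n_0$ then $\bar r\le2A^2k_i$. If $2k_i\le n_0$ and $r_i>A^3k_i$, then \eqref{drop} at time $k_i$ gives $|u_{2k_i}|<Q^{-2Ak_i}$, against $(\cW_{n_0})$.

If $\gamma/6<r_i<\bar r$, then \eqref{rich} and \eqref{slow} give $\sigma(1,k_i)\ge\gamma(r_i/A^4-2)\ge2Kr_i$. By minimality, the germ at $k_i$ is thus regular whenever $r_i<\bar r$. We stop at the first time $k=k_{I+1}$ at which the depth is at least $\bar r$, or the next block would end after time $n$. We take $\Delta_{I+1}=\min(r_{I+1},\bar r)$.

So $k\le n$, and either $\Delta_{I+1}=\bar r$ or $n<k+2\Delta_{I+1}+1$. Lemma \ref{count} a) and \eqref{slow} give
\begin{equation}\label{sizes}
n/1000\le t\le n+2\bar r+1,\qquad\rho\ge0.54\,t,\qquad k\ge t/A^5.
\end{equation}

\begin{Claim}\label{gain}
In case $\cS$ we have $\Phi\le(1-c)t$. In case $\cW$, both $U$ and $\Phi$ are at most $Ct/A$.
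\end{Claim}

\begin{proof}
In case $\cS$, either $\cE\ge\bar r$, or the failure of $(\cS_n)$ gives $(n-1)/100\le\cE+4\Delta_{I+1}+1$. So $\cE\ge cn$, and we apply Lemma \ref{count} c).

In case $\cW$, if $\Delta_{I+1}=\bar r$ then $U\le n\le10t/A$. Otherwise the time $n$ lies in a block of deficit at most $2\bar r$, so $|u_n|\ge Q^{-An}$. As $(\cW_{n-1})$ holds, the failure comes from the number of points off $Z$. Thus $U\le n/A+1\le Ct/A$. We conclude by Lemma \ref{count} b).
\end{proof}

\subsection{Choice of a coordinate}

Call a block $i\le I$ a \emph{close return} if $r_i>k_i/20$. At a close return, the effects of the parameter $a$ at times $0$ and $k_i$ may cancel. If there is no close return, we use the coordinate $a$, so that $P=1$. Otherwise we use a bump.

\begin{Claim}\label{iso}
If there is a close return, the germ has a heavy integer $\nu\le Ct/K$ such that all the close returns end before time $M\nu/3$, and
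\[|z_j-z_0|>5Q^{-20\nu}\qquad(1\le j\le M\nu/3).\]
\end{Claim}

\begin{proof}
Let $i$ be the last close return. It is light, since a heavy block has $r_i\le Kk_i/M$. In case $\cS$ we have $k_i<20\bar r=n/50$. In case $\cW$ we have $k_i\le20p_i\le40U\le Ct/A$.

In both cases $(\cS_{2k_i})$ has order less than $\rho$, so it holds. But \eqref{drop} at time $k_i$ gives $|u_{2k_i}|<Q^{0.99(2k_i-1)}$. Hence $2k_i$ is not light, and there is a heavy $\nu\in[2k_i/K,2Kk_i]$.

In case $\cS$, the integer $n$ is light and $\nu\le Kn$, so $\nu<n/K$. In case $\cW$, we have $\nu\le CKt/A\le t/K$. By \eqref{slow}, $k_{i+1}\le4A^3k_i<M\nu/3$.

Suppose now that $|z_j-z_0|\le5Q^{-20\nu}$ for some $1\le j\le M\nu/3$. Since $\sigma(-M\nu,0)\le\nu$ and $\nu\ge\gamma/4$, repeated use of \eqref{b3} gives $|z_{j-l}-z_{-l}|\le5Q^{-19\nu}$ for $0\le l\le M\nu$. So the dissipation is $j$-periodic on $[-M\nu,j)$, up to errors $Q^{-18\nu}$. By \eqref{rich}, $\sigma(0,j)\ge\min(j,2\nu)$. Therefore
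\[\sigma(-M\nu,0)\ge\lfloor M\nu/j\rfloor\min(j,2\nu)-1>\nu,\]
a contradiction.
\end{proof}

In this situation we let $P$ be a bump of level $\nu$ centered within $Q^{-20\nu}$ of $z_0$.

\subsection{Two failures with the same codes}

Put $\tau=t/K$. Fix the case, the integers $n$, $k$, $\lceil t\rceil$, $\lceil\Phi\rceil$, and the function $P$. Freeze the other coordinates of $\omega$. Divide the corresponding failures according to the classes of Propositions \ref{code} and \ref{past}. Subdivide further, so that the parameters of one class differ by at most $Q^{-C_0\tau}$. Here $C_0$ is large in terms of the constants $C$ of this subsection.

\begin{Claim}\label{diam}
Two parameters of one class satisfy $|\alpha|\le Q^{-t+C_0\tau}$.
\end{Claim}

\begin{proof}
Suppose not. By Claim \ref{iso} for the second orbit, we have $\alpha_0=|\alpha|$ and $\alpha_j\le|\alpha|Q^{j/100}$ for all $j\ge0$. Moreover $\alpha_j=0$ from time $1$ to the end of the last close return. It follows that
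\begin{equation}\label{ok}
\eqref{source}\text{ holds as soon as }k_i\ge2,\quad e\le Q^{-3t},\quad\underline\xi_i\ge C^{-k_i}|u_{k_i}||\alpha|.
\end{equation}
Indeed $\underline\xi_i\ge|\alpha|Q^{k_i/7}$ and $\ell_i\ge Q^{-t-o(1)}$, by Lemma \ref{count} a). A block which is not a close return has in addition $\ell_i\ge Q^{-k_i/10-o(1)}$ and $k_{i+1}\le2k_i$.

\emph{The first step.} In \eqref{pastest} we have $E\le2|\alpha|$. Both germs have depth greater than $0.54t$. So Lemma \ref{depth} c) gives $\xi_0\le Q^{C\tau}|\alpha|^{0.54}$. In particular $Q\xi_0^2=o(\alpha)$.

Near $z_0$ we have $\partial_yf=(O(\epsilon),O(\epsilon^4))$ and $\|D^2f_2\|\le C\epsilon$. With $v_0=(1,s)$, the vector $v_1$ has first component $O(1)$ and second component of size at least $\epsilon/Q$. Taylor's formula and \eqref{pastest} therefore give
\[z'_1-z_1=h\,v_1+\hat\alpha\,u_1,\qquad|h|\le Q^{C\tau}|\alpha|^{0.54},\quad\hat\alpha=(1+o(1))\alpha.\]

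\emph{An auxiliary orbit.} Let $k_*=k_{i_0}$ be the first of the times $k_i$ which is at least $t/\Gamma$. By \eqref{slow} and \eqref{sizes} it exists, and $k_*\le4A^3t/\Gamma\le\tau/A^5$.

Iterate $\hat z_1=z_1+\hat\alpha u_1$, with a horizontal vector, by the second map. Up to time $k_*$ this orbit stays within $Q^\tau|\alpha|$ of the first one. So its numbers $\alpha_j$ obey the same bounds as above. By \eqref{slow}, this distance is also less than the radii $\ell_i$ for $i<i_0$.

By \eqref{init}, $k_2=2$ and $|u_2|=Q^{1-o(1)}$. Hence at time $2$ the orbits $z$ and $\hat z$ are $\alpha_1$-aligned, at distance $(1+o(1))|\alpha||u_2|$. Thanks to \eqref{ok}, Lemmas \ref{lin} and \ref{align} now apply block after block up to time $k_*$. On each block, the ratio $|\hat z_j-z_j|/|u_j|$ changes by a factor at most $2$.

\emph{Back to the second orbit.} Let $j_1=\lceil16At/\gamma\rceil$, so that $\beta^{j_1}\le Q^{-t}$. For $j_1\le j\le k_*$, Taylor's formula and \eqref{drop} give
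\[|z'_j-\hat z_j|\le|h||v_j|+Q^{3j}|h|(|h|+|\alpha|)\le Q^{C\tau}|\alpha|^{1.08}\le Q^{-\tau}|\alpha|.\]
Also $|u'_j-u_j|\le Q^{3j}(|h|+|\alpha|)\le Q^{-\tau}$. Since $k_*\le n_0$, we have $|u_j|\ge Q^{-Aj}$. So these errors are negligible with respect to $|\hat z_j-z_j|$ and $|u_j|$.

Therefore Lemma \ref{align} applies to the orbits $z$ and $z'$ on the flat interval $[j_1,k_*]$, with $e=1$. By \eqref{rich}, $\sigma(j_1,k_*)\ge\gamma k_*/A-2\gamma j_1\ge6t$. So at time $k_*$ the two orbits are $(Q^{-3t}+\max_{0<j<k_*}\alpha_j)$-aligned. This is the alignment from which the induction of Proposition \ref{code} starts, with $e=Q^{-3t}$.

Moreover $\xi_*\ge C^{-k_*}|\alpha|$, and $\xi_{k_*}\le Q^{-b_{i_0}}$ because $b_{i_0}\le3A^3k_*\le\tau$. By \eqref{ok}, Proposition \ref{code} gives $|\alpha|\le C^kQ^{-t}$. As $k\le Ct$, this is a contradiction.
\end{proof}

\subsection{End of the proof}

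A failing germ has memory greater than $2K\rho\ge t+1$. In case $\cS$, the integer $2n$ is not heavy, so the dissipation reaches $t+1$ within $2Mn$ backward steps. We may thus use the first count of Proposition \ref{past} in case $\cW$, and the second one in case $\cS$.

There are at most $Q^{C\tau}$ choices for $P$ and for the integers fixed above. The coordinate of $P$ is uniform on an interval of length at least $Q^{-C\tau}$. By Claim \ref{diam} and Fubini's theorem, the failures with a given $\lceil t\rceil$ have probability at most
\[Q^{-t+\Phi+dt+Ct/K}\quad\text{in case }\cW,\qquad Q^{-t+\Phi+Ct/K}\quad\text{in case }\cS.\]
(These events are analytic sets, hence measurable.) Since $d<1$, Claim \ref{gain} bounds both numbers by $Q^{-ct}$ for $K$ and $A$ large. By \eqref{sizes}, $t\ge c\gamma$, and the sum over $\lceil t\rceil$ is $o(1)$. This proves Theorem \ref{main}.\qed

\begin{proof}[Proof of Proposition \ref{past}]
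Cut the past at the least $m$ with $\sigma(-m,0)\ge t$. Then $m\le t/\kappa+1$ and $\sigma(-m,0)\le Ct$. By flatness, $\Delta(-m,0)\le\tau$.

\emph{A chart around each germ.} In the orthonormal frames directed by the $v_j$, the matrices $Df(z_j)$ are triangular. On any subinterval of $[-m,0]$, the normal component is multiplied by at most $Q^\tau$ forwards, and the tangential one by at most $Q^\tau$ backwards. Prescribe the normal component at time $-m$ and the abscissa at time $0$. The linearized orbit equation then has an inverse of norm at most $Q^{C\tau}$, for the supremum norm.

We apply the implicit function theorem with $\varrho=Q^{-C_1\tau}$ and $C_1$ large. Take a line $\mathcal L$, a parameter and an abscissa $x$ which are $\varrho^2$-close to the line $z_{-m}+\R v_{-m}$, to the parameter of the germ and to $x_0$. There is a unique orbit segment, $\varrho$-close to the germ, which starts on $\mathcal L$ and ends at a point $(x,Y)$. Its derivatives of order one in all the data, and of order at most three in $x$, are at most $Q^{C\tau}$.

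Carry the direction of $\mathcal L$ along this segment, so that its final slope is $\partial_xY$. The projective action along the germ has derivative at most $Q^{2\tau}$ on any subinterval. So these directions stay within $Q^{C\tau}\varrho$ of those of the germ. Hence the expansion and the Jacobian at each step are those of the germ, up to a factor $2$. The two identities in the proof of Lemma \ref{align}, taken for infinitely close orbits, now give
\[|\partial_x^2Y|\le1,\qquad|\partial_\alpha Y|\le1,\qquad\|\partial_{\mathcal L}Y\|\le C^mQ^{-\sigma(-m,0)+\Delta(-m,0)}\le Q^{-t+C\tau}.\]
So the functions $x\mapsto Y$ for two choices of line and parameter differ by at most $E$. By interpolation with the third derivative, their slopes differ by at most $Q^{C\tau}E^{2/3}$. Thus \eqref{pastest} holds whenever the second germ belongs to the chart of the first.

\emph{The classes.} Cut $[-m,0]$ at the times $j$ where
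\[\sigma(-m,j)/\Gamma+(j+m)/2-\Delta(-m,j)\]
is at least equal to all its previous values. The times $-m$ and $0$ are among them. Each piece is weakly flat. If it has length $p$ and deficit $\Delta$, then $p-1\le2\Delta$. So its radius is at least $\ell'=(\log L)^{-3}Q^{-3\Delta}$.

We record $m$, the cutting times, the times spent in $Z$, and each $\lfloor\Delta\log Q\rfloor$. We record the abscissa at the start of each piece, with precision $\ell'/10$. Finally we record $z_{-m}$, the direction of $v_{-m}$, $x_0$ and the parameter, with precision $\varrho^2/10$.

If $S$ of the $m$ times are in $Z$, the number of classes is at most $Q^{C\tau+o(m)}N^SL^{m-S}$. By \eqref{b1}, $\kappa S\le dt+\kappa$ and $m-S\le t/\gamma+1\le\tau$. If $m\le CMt$, then moreover $\kappa S\le\tau$. This gives both counts.

Take two germs of one class. In the chart of the first, consider the orbit which has the line, the parameter and the final abscissa of the second. We compare it with the second germ. They are $0$-aligned at time $-m$, at distance at most $2\varrho$. At the start of each later piece, the recorded abscissa and \eqref{hor} show that their distance is less than the radius. So Lemmas \ref{lin} and \ref{align} apply to every piece, and the orbits are $0$-aligned at time $0$. They have the same abscissa there, so they coincide by \eqref{hor}. Hence the second germ belongs to the chart of the first.
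\end{proof}

\section{Discussion on the scope of the result}\label{sec5}

\subsection{The role of the bumps}

The condition $d+P<1$ of \cite{BM} appears twice in the last step of the selection. In case $\cW$ the pasts have dimension $d$ close to one, and the excluded futures have exponent $O(1/A)$. In case $\cS$ the excluded futures have exponent $1-c$, and only pasts of dimension $O(1/K)$ are concerned.

The bumps serve only for the germs which have a close return. For all the others, the translation $a$ suffices. The amplitude of a bump of level $\nu$ must be at least $Q^{-C\nu}$, and this is why the smoothness is finite.

\begin{ques}
Does Theorem \ref{theoA} hold for an open set of $C^\infty$ families with finitely many parameters?
\end{ques}

\subsection{The dimension of the measure}

The points selected in section \ref{sec2} spend at least $99\%$ of their time off $Z$, along a sequence of times. Hence $\int\sigma\,d\mu\ge0.99\gamma$, and Young's formula \cite{Y} gives $\dim\mu\le1+C/\gamma$. The attractor is thick because of orbits which are rare for $\mu$, and \eqref{credit} relies on this.

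\begin{ques}
Are there abundant non-uniformly hyperbolic attractors of the plane whose SRB measure has dimension close to two?
\end{ques}

\end{document}
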